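\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\A{\mathbb A}
\def\U{\mathrm U}\def\GL{\mathrm{GL}}\def\Ad{\mathrm{Ad}}
\def\diag{\mathrm{diag}}\def\Frac{\mathrm{Frac}\,}\def\tr{\mathrm{tr}\,}
\def\f{\mathbf f}\def\g{\mathbf g}\def\I{\mathbf I}\def\R{\mathbf R}
\def\cQ{\mathcal Q}\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cI{\mathcal I}\def\cE{\mathcal E}
\def\X{\mathfrak X}\def\Xc{\mathfrak X^{\rm crit}}\def\p{\mathfrak p}\def\m{\mathfrak m}
\def\half{\tfrac12}\def\iu{\sqrt{-1}}

\title[$p$-adic $L$-functions for $\U(r,s)\times\U(r-1,s)$]{$p$-adic $L$-functions for $\U(r,s)\times\U(r-1,s)$\\ in the whole shifted piano range}
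\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to a pair of Hida families on $\U(r,s)\times\U(r-1,s)$ a square-root $p$-adic $L$-function in $2(r+s)-1$ variables. We prove its interpolation formula, with explicit factors at $p$ and at infinity, throughout the shifted piano range. For $\U(2,1)\times\U(1,1)$, Harris, Hsieh and Yamana obtained the formula on one face of this range, under a hypothesis on the tame conductor. Both restrictions are removed.
\end{abstract}

\maketitle

\section{Introduction}

By the Ichino--Ikeda formula, the diagonal period of a cusp form on $\U(n)\times\U(n-1)$ is a square root of a central Rankin--Selberg value. Harris, Hsieh and Yamana \cite{HHY} used this to construct a five-variable $p$-adic $L$-function for $\U(2,1)\times\U(1,1)$. If $(k_1,k_2;k_3)$ and $(k_1';k_3')$ are the two weights, its natural range of interpolation is the \emph{shifted piano range}
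\[k_1\le k_1'\le k_2,\qquad k_3\le k_3'.\]
Their main result \cite[Theorem 1.2]{HHY} is the interpolation formula on the face $k_1'=k_1$. It assumes that the tame levels are products of split primes. It also assumes a hypothesis $(H_3)$: the tame level on $\U(1,1)$ divides the square of the conductor of the nebentypus. They expect the formula to hold in the whole range \cite[Remark 1.3(5)]{HHY}.

We prove the formula in the whole range and without $(H_3)$. It is a special case of a theorem for $\U(r,s)\times\U(r-1,s)$ with any $r\ge2$ and $s\ge1$, in which ramification at non-split primes is also allowed.

Let $E\subset\C$ be an imaginary quadratic field of discriminant $-D_E$, and let $p>3$ be a prime that splits in $E$. We identify $\C$ with $\C_p$; this singles out a prime $\p$ of $E$ above $p$.

\subsection{Hida families}\label{ss:hida}
Put $n=r+s$. Let $D=\diag(d_1,\dots,d_n)$, where $d_i\in\Z_{(p)}^\times$ is positive exactly for $i\le r$, and $d_r=1$. Let $G=\{g\mid{}^t\bar gDg=D\}$ be its unitary group, and let $H$ be the stabilizer of the basis vector $e_r$. Any pair of Hermitian spaces of signatures $(r,s)\supset(r-1,s)$ takes this form after scaling. Objects attached to $H$ carry a prime, and their coordinates are indexed by $i\ne r$.

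For each split prime $l$ we choose a prime of $E$ above it, namely $\p$ if $l=p$, and identify $G(\Q_l)$ with $\GL_n(\Q_l)$. Let $B=TN$ be the upper triangular Borel subgroup of $\GL_n$, and $P=MU\supset B$ the parabolic subgroup with $M=\GL_r\times\GL_s$. Their modulus characters are $\delta_B$ and $\delta_P$.

A weight is a tuple of integers $k=(k_1\le\dots\le k_r;\,k_{r+1}\le\dots\le k_n)$. We call it \emph{discrete} if $k_{r+1}-k_r\ge n$. Put $k(t)=\prod t_i^{k_i}$ and $|k|=\sum k_i$. Let $L_k$ be the representation of $M$ of highest weight $-k$. A holomorphic form of weight $k$ will mean a holomorphic automorphic form on $G(\A)$ which is a highest weight vector of weight $-k$ for $\U(r)\times\U(s)$. On such forms fixed by $N(\Z_p)$ we have the operators
\[\cU_t=\delta_P(t)k(t)^{-1}\sum_{u\in N(\Z_p)/tN(\Z_p)t^{-1}}ut\]
for dominant $t\in T(\Q_p)$, that is, for $t$ with $tN(\Z_p)t^{-1}\subset N(\Z_p)$.

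Let $\cO$ be a finite extension of $W(\overline{\mathbb F}_p)$. Let $\I$ be a normal domain, finite and torsion-free over a local factor of $\cO[[T(\Z_p)]]$. A point $Q:\I\to\C_p$ has weight $k$ and finite part $\epsilon$ if $Q(t)=k(t)\epsilon(t)$ on $T(\Z_p)$, with $\epsilon$ of finite order.

Fix a tame level $K=\prod_{l\ne p}K_l$. At split primes $K_l$ is to be a mirabolic congruence subgroup $K_1(l^{c})$. At non-split primes it may be any open compact subgroup stable under $g\mapsto\bar g$. A \emph{Hida family} $\f$ is a non-zero ordinary $\I$-adic cusp form of level $K$ which is an eigenvector of the $\cU_t$ and of all double cosets $KgK$. Thus our families are new outside $p$.

Let $\X_\f$ be the set of points $Q$ of discrete weight such that $\f_Q$ is a classical form generating an irreducible tempered representation $\pi$. Let $\alpha(t)$ be the $\cU_t$-eigenvalue of $\f_Q$. We extend $\alpha$ to a character of $T(\Q_p)$; its restriction to $T(\Z_p)$ is $Q^{-1}$. Put
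\[\chi=(\chi_1,\dots,\chi_n)=\alpha\,k\,\delta_B^{1/2}\delta_P^{-1}.\]

Let $\g$ be an $\I'$-adic Hida family on $H$ of level $K'$. We define $\X_\g$ in the same way, and require in addition that the control theorem (\S\ref{ss:control}) hold at $Q'\in\X_\g$. We write $\sigma$ for the representation generated by $\g_{Q'}$. Put
\[\R=\I\,\widehat\otimes_\cO\,\I',\qquad\R'=\R\otimes_{\I'}\Frac\I'.\]
As in \cite{HHY}, we replace $\cO$, $\I$ and $\I'$ by finite extensions when necessary. In particular $\R[1/p]$ is a normal domain.

\subsection{The $L$-series and the modified Euler factors}
We write $L(\tau,\pi\times\sigma^\vee)$ for the complete Rankin--Selberg $L$-function of the base changes to $E$, and $L(\tau,\pi,\Ad)$ for the complete adjoint $L$-function. With $k_{n+1}=\infty$, the shifted piano range is
\[\Xc=\{\cQ=(Q,Q')\in\X_\f\times\X_\g\mid k_i\le k_i'\le k_{i+1}\text{ for all }i\ne r\}.\]
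Put $m=|k'|-|k|$. Let $\psi=\prod\psi_v$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi\iu x}$. We set $\cE_\infty(\cQ)=(-1)^{(n-1)|k'|}$. Following Coates and Perrin-Riou \cite{CPR}, we define
\[\cE_p(\cQ)=\frac{\prod_{i\le j}\gamma(\half,\chi_i\chi_j'^{-1},\psi_p)^{-1}\prod_{i>j}\gamma(\half,\chi_i^{-1}\chi_j',\psi_p^{-1})^{-1}}{L(\half,\pi_p\times\sigma_p^\vee)}.\]
Here $1\le i,j\le n$ and $j\ne r$, and the gamma factors are Tate's. For $(r,s)=(2,1)$ this is the factor of \cite[\S7.9]{HHY}.

\subsection{The periods}\label{ss:periods}
The map $\varphi\mapsto\varphi^\natural$, $\varphi^\natural(g)=\varphi(\bar g)$, sends $\pi$ onto $\pi^\vee$ and is a tensor product of local maps (cf.\ \cite[\S7.2]{HHY}). At a split prime $l$, including $p$, we realize $\pi_l$ and $\pi_l^\vee$ in their Whittaker models for $\psi_l$ and $\psi_l^{-1}$. With $w_n$ the antidiagonal permutation matrix, put
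\begin{gather*}
\widetilde W(g)=W(w_n{}^tg^{-1}),\qquad W^\natural(g)=\widetilde W(gD^{-1}),\\
\langle W,W^\vee\rangle_l=\frac{\zeta_l(n)}{L(1,\pi_l,\Ad)}\int_{N_{n-1}\backslash\GL_{n-1}}(WW^\vee)(\diag(h,1))\,dh.
\end{gather*}
Write $\f_Q=\otimes W_v$ and $\f_Q^\natural=\otimes W_v^\natural$. Here $W_l$ is the essential vector for split $l\ne p$ and $W_p$ is the ordinary vector, both with value $1$ at the identity. At non-split primes $q$ and at infinity we normalize the pairings by
\[\langle W_q,W_q^\natural\rangle_q=1,\qquad\langle W_\infty,W_\infty^\natural\rangle_\infty=k(D)^{-1}/\dim L_k.\]
The Petersson pairing for the Tamagawa measure is then $\mathrm{Pet}(\f_Q)\prod_v\langle\ ,\ \rangle_v$. The number $\mathrm{Pet}(\f_Q)$ is the Petersson norm of the vector-valued newform, up to local factors. As in \cite[\S7.7]{HHY} we put
\[\Xi_{\f_Q}=2^{\varkappa_\pi}L(1,\pi,\Ad)/\mathrm{Pet}(\f_Q),\]
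where $2^{\varkappa_\pi}$ is the order of the component group of $\pi$. The vectors $W_v'$ and the period $\Xi_{\g_{Q'}}$ are defined in the same way.

Define $\varphi^\flat=\otimes W_v^\flat\in\sigma^\vee$ as follows. For split $l\ne p$, $W_l^\flat$ is the normalized essential vector. At non-split places, $W_v^\flat$ is the multiple of $W_v'^\natural$ with $\langle W_v',W_v^\flat\rangle_v=1$. Finally
\[W_p^\flat=(\chi'\delta_{B'}^{1/2})(t)^{-1}\,\widetilde{tW_p'}\]
with $t\in T'(\Q_p)$ sufficiently dominant. Let $\Omega_{\g_{Q'}}$ be the Petersson pairing of $\g_{Q'}$ and $\varphi^\flat$. It is non-zero and independent of $t$ (\S\ref{ss:theta}).

Let $A_0=\C/\mathfrak o_E$, with coordinate $w$. The character $\psi_p$ identifies $A_0[\p^\infty]=E_\p/\mathfrak o_{E,\p}$ with $\mu_{p^\infty}$. We write an algebraic differential on $A_0$ as $\Omega_\infty\,dw=\Omega_\p\,dt/t$, and put $\mho=2\pi\iu\,\Omega_\p/\Omega_\infty$.

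\subsection{The $p$-adic $L$-functions}
For $\cQ\in\Xc$ put
\[L^{\rm alg}(\cQ)=C\,\mho^{2m}\,\frac{L(\half,\pi\times\sigma^\vee)}{\Xi_{\f_Q}\,\Xi_{\g_{Q'}}\,\Omega_{\g_{Q'}}^2}\,\cE_\infty(\cQ)\,\cE_p(\cQ).\]
The constant $C\ne0$ is defined in \S\ref{ss:proof} and depends only on $E$ and $D$. Let $\Sigma$ be the finite set of non-split primes at which $E$, $D$, $K$ or $K'$ is ramified. For $q\in\Sigma$ and $\xi_q\in\cO[G(\Q_q)]$, let $\cI_q(\xi_qW_q,W_q^\flat)$ be the normalized local Ichino--Ikeda integral (\ref{eq:local}).

\begin{theorem}\label{thm:main}
Let $\f$ and $\g$ be Hida families on $G$ and $H$.
\begin{enumerate}
\item For each choice of $(\xi_q)_{q\in\Sigma}$ there is $\mathscr L\in\R'$, unique up to sign, which is regular at every $\cQ\in\Xc$ and satisfies
\[\cQ(\mathscr L)^2=L^{\rm alg}(\cQ)\prod_{q\in\Sigma}\cI_q(\xi_qW_q,W_q^\flat).\]
\item There is $\mathbf L\in\Frac\R$ which is regular, with value $L^{\rm alg}(\cQ)$, at every $\cQ\in\Xc$ such that $\mathrm{Hom}_{H(\Q_q)}(\pi_q,\sigma_q)\ne0$ for all $q\in\Sigma$.
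\end{enumerate}
\end{theorem}

For the groups and levels of \cite{HHY} the factors at $\Sigma$ equal $1$. Let $\Omega(\sigma)$ be the canonical period of \cite[\S1.4]{HHY}. Put $\Xi^*_{\f_Q}=\iu^{\,-|k|}\Xi_{\f_Q}$, where the Petersson pairing is now taken for the measure of \cite[\S7.3]{HHY}.

\begin{theorem}\label{thm:21}
Let $\f$ and $\g$ be Hida families on $\U(2,1)$ and $\U(1,1)$ as in \cite{HHY}, new outside $p$, whose tame levels are arbitrary products of split primes. There is $\mathscr L_{\f,\g}\in\R'$ such that
\[\cQ(\mathscr L_{\f,\g})^2=\mho^{2m}\,\frac{L(\half,\pi\times\sigma^\vee)}{\Xi^*_{\f_Q}\,\Omega(\sigma)^2}\,\iu^{\,m}\,\cE_p(\cQ)\]
for all $\cQ=(Q,Q')$ with $Q\in\X_\f$, $k_1\le k_1'\le k_2$ and $k_3\le k_3'$.

Moreover, suppose that an element of $\R'$ satisfies this formula on the face $k_1'=k_1$, with $\Xi^*_{\f_Q}$ replaced by any non-zero numbers depending only on $Q$. Then it satisfies the same formula in the whole range.
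\end{theorem}

\begin{remark}
(1) The period $\Xi^*_{\f_Q}$ is that of \cite{HHY} computed in an orthogonal basis, and the two differ by an elementary factor depending only on $Q$. We find $\iu^{\,m}$ where \cite{HHY} has $(-\iu)^m$. Replacing $\psi_p$ by $\psi_p^{-1}$ in $\cE_p$ exchanges the two, up to a sign depending only on $Q$. With this understanding, the last assertion of Theorem \ref{thm:21} is the statement expected in \cite[Remark 1.3(5)]{HHY}.

(2) The control theorem holds at every discrete weight for $\U(1,1)$; for $s=1$ in general see \cite[Theorem 4.4]{HHY}. For $s\ge2$ Hida proved it for sufficiently regular weights, and we do not enlarge its known range.

(3) We do not evaluate the factors at $\Sigma$ in general. We interpolate them, which is how part (2) of Theorem \ref{thm:main} follows from part (1).
\end{remark}

\subsection{Earlier work and the method}
In the piano range, where no differential operator intervenes, square-root $p$-adic $L$-functions were constructed by Hsieh and Yamana \cite{HY} for $\U(3)\times\U(2)$. For higher rank see Dimitrakopoulou \cite{Dim}, Y.~Liu \cite{YL}, and D.~Liu and Sun \cite{LS}. In the shifted piano range and in higher rank, Harris \cite{Har21} constructed a one-variable measure for a fixed form on $G$. The interpolation of Maass--Shimura operators is due to Eischen, Fintzen, Mantovan and Varma \cite{EFMV} and to Graham, van Hoften and Howe \cite{GHH}. The latter authors also discuss its possible use for unitary periods.

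The restriction $k_1'=k_1$ in \cite{HHY} arises because only the highest weight component of a Fourier--Jacobi coefficient is controlled there. We work instead with expansions at CM points. Serre--Tate theory gives a measure on the dual $X$ of $U$, whose moments are Maass--Shimura derivatives. Since $\f$ is ordinary, this extends to a measure on $(N\cap M)\times X$, and the moments in the new variables are the other components of the vector-valued form. The mechanism is that of Manin's bounded modular symbols and of Emerton's ordinary parts \cite{Em}.

The test vectors at $p$ and at infinity are then the locally constant part and the polynomial part of a single monomial in $n-1$ coordinates. We compute the zeta integral of the first from a theorem of Li, Liu, Su and Sun \cite{LLSS}. We compute that of the second from the norms of Gelfand--Tsetlin vectors. To remove $(H_3)$ we use two tame test vectors, which lose coprime Euler factors.

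\section*{Notation}
We write $\A^{p\infty}$ for the finite ad\`eles away from $p$, and $N_M=N\cap M$. The elementary matrices are $E_{ij}$. The spaces $\p_+$ and $\p_-$ are the upper right and lower left blocks of $\mathfrak{gl}_n(\C)$, and holomorphic forms are killed by $\p_-$. Order the indices by
\[r+1\prec\dots\prec n\prec1\prec\dots\prec r,\]
and let $\mathrm{pos}(i)$ be the position of $i$ in this order. Put $a_i=k_i'-k_i$ for $i\neq r$. The Harish-Chandra parameters of $\pi_\infty$ and $\sigma_\infty$ are
\[\lambda_i=-k_i+\tfrac{n+1}2-\mathrm{pos}(i),\qquad\mu_j=\lambda_j-a_j-\half.\]
On $\Xc$ we have $\lambda_i>\mu_j$ exactly when $i\le j$.

From the endoscopic classification \cite{Mok,KMSW} we use the following. A tempered cuspidal representation has multiplicity one. Its components at split primes are generic and are determined by its near equivalence class. Cuspidal representations of regular weight are tempered, by \cite{Car} in addition.

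\part{Geometric Theory}

\section{Modular forms on unitary groups}

\subsection{$p$-adic avatars}
We call a smooth function $\varphi$ on $G(\Q)\backslash G(\A)$ \emph{nearly holomorphic} if it is $\U(r)\times\U(s)$-finite, is killed by a power of $\p_-$, and is rapidly decreasing with all its derivatives. The action of $\U(r)\times\U(s)$ on such functions extends to an algebraic action of $M(\C)$.

Put $\mathcal G=G(\A^{p\infty})\times P(\Q_p)$. For $g\in\mathcal G$, let $g*\varphi$ be obtained by translating $\varphi$ by $g$ and letting the Levi part of $g_p$ act at infinity through $M(\Q_p)\subset M(\C)$. The \emph{avatar} of $\varphi$ is the function on $\mathcal G$ given by
\[\widehat\varphi(g)=\bigl(\varpi\,(g*\varphi)\bigr)(1),\qquad\varpi=\diag(\mho1_r,\mho^{-1}1_s)\in M(\C).\]
Clearly $\widehat{b*\varphi}(g)=\widehat\varphi(gb)$. By weak approximation $G(\Q)G(\A^{p\infty})$ is dense in $G(\A)$. Hence $\varphi$ is determined by the restriction of $\widehat\varphi$ to $G(\A^{p\infty})$.

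We recall the geometric meaning of $\widehat\varphi$; see \cite{Har86}, \cite[Chapter 8]{Hid} and \cite[\S1.2]{GHH}. At neat level, the locally symmetric space of $G$ is a union of components of a moduli space of polarized abelian varieties $A$ with $\mathfrak o_E$-action. An element $g\in\mathcal G$ gives the variety $A_g$ with lattice $g\mathfrak o_E^n$, which is isogenous to $A_0^r\times\bar A_0^s$.

Consider the rank $n$ summand of the de Rham homology of $A$ on which $E$ acts by its given embedding. A \emph{frame} is a basis of this summand whose last $s$ members span the Hodge filtration. Nearly holomorphic forms are algebraic functions on the bundle of frames, and $\varphi(g)$ is the value at $A_g$ with the Betti frame $(e_i)$. The action of $\mathfrak{gl}_n$ on these functions is given by the Gauss--Manin connection and the Kodaira--Spencer isomorphism.

The Igusa tower classifies ordinary $A$ together with isomorphisms $\mu_{p^\infty}^r\simeq A[\p^\infty]^\circ$ and $(\Q_p/\Z_p)^s\simeq A[\p^\infty]^{\rm et}$. These data and the unit root splitting determine a canonical frame. For $g\in\mathcal G$, the basis $(g_pe_i)$ of the $\p$-adic Tate module makes $A_g$ a point $x_g$ of the tower. At this point the unit root splitting is the splitting by complex multiplication. So the canonical frame is obtained from $(e_i)$ by applying the Levi part of $g_p$ and a fixed central element $\varpi_0$ of $M(\C)$.

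We compute $\varpi_0$ on $A_0$. Put $\delta=\sqrt{-D_E}$. In the first block the canonical vector is $t\,\partial/\partial t=(\Omega_\p/\Omega_\infty)\,\partial/\partial w$. In the second block it is $\pm\delta^{-1}dt/t$, because the Weil pairing is $\mathrm{Tr}(\delta^{-1}x\bar y)$. De Rham duality identifies $dw$ with $\pm\delta/2\pi\iu$ times the Betti vector. Therefore
\[\varpi_0=\diag\bigl((2\pi\iu)^{-1}\mho1_r,\ \pm\mho^{-1}1_s\bigr).\]

Suppose that $\varphi$ is fixed by $U(\Z_p)$. Evaluating $\varpi_0^{-1}\varpi\varphi$ at the canonical frame gives a $p$-adic modular form. It is a bounded function on the Igusa tower, by quasi-compactness, and its value at $x_g$ is $\widehat\varphi(g)$. We use this normalization to regard classical forms as $p$-adic forms.

\subsection{Hida theory}\label{ss:control}
We use the following results of Hida \cite{Hid02}, \cite[Chapters 5 and 8]{Hid}.

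The eigenvalues of $\cU_t$ on holomorphic cusp forms of any weight are $p$-integral. If the weight is discrete, the ordinary vectors in $\pi_p$ form at most a line. Since $\alpha$ takes unit values, $\mathrm{ord}_p\chi_i(p)=-\lambda_i$, and likewise $\mathrm{ord}_p\chi_j'(p)=-\mu_j$. In particular the inverse gamma factors in $\cE_p$ are finite.

Ordinary $\I$-adic cusp forms of level $K$ are $\I$-valued functions on the Igusa tower. After inverting $p$ they form a finite projective $\I[1/p]$-module $\mathbf S$. We say that \emph{the control theorem holds at $Q$} if $\mathbf S\otimes_Q\C_p$ maps isomorphically onto the space of ordinary holomorphic cusp forms of level $K$, weight $k$ and finite part $\epsilon$. This is the case if $\epsilon=1$, $k$ is regular, and $k_{r+1}-k_r$ is large in terms of the other differences $k_{i+1}-k_i$. It follows that $\Xc$ is Zariski dense in $\mathrm{Spec}\,\R$.

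\subsection{Serre--Tate expansions}
Let $X$ be the space of $s\times r$ matrices, in duality with $U$ by $\tr(xu)$. The next proposition is a pointwise form of \cite[Theorems A and C]{GHH}; see also \cite{EFMV}. We include the argument because we need the constant.

\begin{proposition}\label{prop:ST}
For a suitable choice of sign in $c=\pm(2\pi\iu)^{-1}$, let polynomials $F\in\C[X]$ act on automorphic forms by $x_{ji}\mapsto cE_{i,r+j}$. Let $\varphi$ be a holomorphic cusp form fixed by $U(\Z_p)$, and let $g\in G(\A^{p\infty})\times M(\Q_p)$. Then there is a measure $\m_{\varphi,g}$ on $X(\Z_p)$, bounded independently of $g$, such that
\[\int\psi_p(\tr xu)F(x)\,d\m_{\varphi,g}(x)=\widehat{uF\varphi}(g)\qquad(u\in U(\Q_p),\ F\in\C[X]).\]
The measures $\m_{\f_Q,g}$ are the specializations of one $\I$-valued measure.
\end{proposition}

\begin{proof}
The point $x_g$ is a canonical lift. The formal neighbourhood of its reduction is a formal torus with Serre--Tate coordinates $t_{ij}$, where $i\le r$ and $j\le s$. Write the expansion of the $p$-adic form attached to $\varphi$ as $\int\prod t_{ij}^{x_{ji}}\,d\m_{\varphi,g}(x)$. The uniform bound and the last assertion follow at once.

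The lattices $g_p\Z_p^n$ and $g_pu\Z_p^n$ have the same graded pieces. Hence $x_{gu}$ and $x_g$ have the same reduction. The extension class of $A_{gu}[\p^\infty]$ is $(\psi_p(\pm u_{ij}))$, and we choose the sign of the coordinates so that $t_{ij}(x_{gu})=\psi_p(u_{ij})$.

By Katz's theorem \cite[Theorem 4.3.1]{Katz}, the Gauss--Manin connection along $t_{ij}\,\partial/\partial t_{ij}$ is the constant matrix $\pm E_{i,r+j}$ in the canonical frame. Conjugation by $\varpi_0^{-1}\varpi$ multiplies $\p_+$ by $\pm2\pi\iu$. So $t_{ij}\,\partial/\partial t_{ij}$ corresponds to $cE_{i,r+j}$ on all nearly holomorphic forms fixed by $U(\Z_p)$. Now differentiate the expansion and evaluate it at $x_{gu}$.
\end{proof}

\section{Theta operators and theta elements}

\subsection{The theta operator}\label{ss:model}
Let $M$ act on $X$ by $x\cdot(m_1,m_2)=m_2^{-1}xm_1$, and put $Y=N_M\times X$. Fix $Q\in\X_\f$.

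We realize $L_k$ as the space of restrictions to $N_M$ of the regular functions on $M$ that transform on the left by $k^{-1}$ under lower triangular matrices. Its highest weight vector is the constant $1$. Since $\pi_\infty$ is a holomorphic discrete series, it equals $\mathrm{Sym}(\p_+)\otimes L_k$. Using $x_{ji}\mapsto cE_{i,r+j}$, we identify $\pi_\infty$ with the space $L_k\otimes\C[X]$ of polynomials on $Y$, so that $W_\infty=1$.

Let $I(\chi)$ be the normalized induction of $\chi$ from the lower triangular Borel subgroup $\bar B$. For $\phi\in C_c^\infty(Y(\Q_p))$, let $f_\phi\in I(\chi)$ be the section supported on $\bar BN$ with
\[f_\phi(\nu u)=\int_{X(\Q_p)}\phi(\nu,x)\psi_p(\tr xu)\,dx\qquad(\nu\in N_M,\ u\in U).\]
By second adjointness there is a map $I(\chi)\to\pi_p$ which sends $f_{1_{Y(\Z_p)}}$ to $W_p$. By uniqueness of Whittaker functionals it is the Jacquet integral $f\mapsto W_f$.

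Let $\mathcal F_k=C_c^\infty(Y(\Q_p))\otimes L_k\otimes\C[X]$. This is a space of locally polynomial functions on $Y(\Q_p)$. Define
\[\vartheta_Q:\mathcal F_k\to\pi,\qquad\vartheta_Q(\phi F)=F\otimes W_{f_\phi}\otimes\bigotimes_{l\ne p}W_l.\]
Then $\vartheta_Q(1_{Y(\Z_p)})=\f_Q$. A change of variables shows that $\vartheta_Q(b\Phi)=b*\vartheta_Q(\Phi)$ for $b\in B(\Q_p)$, where
\begin{equation}\label{eq:action}
\begin{gathered}
(\nu'\Phi)(\nu,x)=\Phi(\nu\nu',x\cdot\nu'),\qquad(u\Phi)(\nu,x)=\psi_p(\tr xu)\Phi(\nu,x),\\
(t\Phi)(\nu,x)=\alpha(t)\Phi(t^{-1}\nu t,x\cdot t).
\end{gathered}
\end{equation}
As $\alpha$ takes unit values, this action preserves the $p$-adic supremum norm.

\begin{proposition}\label{prop:measure}
For $g\in G(\A^{p\infty})$ there is an $\I$-valued measure $\m_g$ on $Y(\Q_p)$ such that
\[\int\Phi\,dQ(\m_g)=\widehat{\vartheta_Q(\Phi)}(g)\qquad\text{for all }Q\in\X_\f\text{ and }\Phi\in\mathcal F_k.\]
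\end{proposition}

\begin{proof}
Fix $Q$ and a basis $(F_i)$ of $L_k$. For $g\in G(\A^{p\infty})\times M(\Q_p)$ put $\ell_g(\Phi)=\widehat{\vartheta_Q(\Phi)}(g)$.

Call $\Phi$ \emph{basic} if it is supported on $Y(\Z_p)$ and there has the form $\sum F_i(\nu)\phi_i(x)$, with $\phi_i$ locally polynomial. The forms $\varphi_i=\vartheta_Q(1_{Y(\Z_p)}F_i)$ are holomorphic and fixed by $U(\Z_p)$. Each $\phi_i$ is a linear combination of functions $\psi_p(\tr xu)F(x)$. So Proposition \ref{prop:ST} gives
\[\ell_g(\Phi)=\sum_i\int\phi_i\,d\m_{\varphi_i,g}.\]
The $F_i$ are linearly independent on $N_M(\Z_p)$. Hence $|\ell_g(\Phi)|\le C_Q\|\Phi\|$ for basic $\Phi$, with $C_Q$ independent of $g$ and $\Phi$.

Now let $\Phi\in\mathcal F_k$ be arbitrary, and take $t$ sufficiently dominant. Cutting $\Phi$ along the cosets $tN_M(\Z_p)t^{-1}\nu_j$, we get a finite sum
\[\Phi=\sum_j\nu_j^{-1}t\,\Phi_j\]
with $\Phi_j$ basic and $\|\Phi_j\|\le\|\Phi\|$. Since $\ell_g(\nu_j^{-1}t\Phi_j)=\ell_{g\nu_j^{-1}t}(\Phi_j)$, the same bound holds for $\Phi$. Thus $\ell_g$ is continuous for the supremum norm. It is therefore integration against the bounded measure given by its values on locally constant functions.

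It remains to interpolate these values. If $\Phi$ is the characteristic function of an open compact set, then $\Phi_j$ is $\alpha(t)^{-1}$ times the characteristic function of a set $N_M(\Z_p)\times X_j$. We can take $t$, $\nu_j$ and $X_j$ independent of $Q$, and then
\[\ell_g(\Phi)=\alpha(t)^{-1}\sum_j\m_{\f_Q,\,g\nu_j^{-1}t}(X_j).\]
This is the specialization of an element of $\I$. These elements are well defined and additive in the set, because $\X_\f$ is Zariski dense.
\end{proof}

\subsection{The branching monomial}\label{ss:monomial}
Write $\nu=(\nu_1,\nu_2)\in N_M$, and let $x^{(r)}$ be the last column of $x\in X$. Define $n-1$ functions on $Y$ by
\[y_i=(\nu_1)_{ir}\quad(i<r),\qquad y_{r+j}=(\nu_2x^{(r)})_j\quad(1\le j\le s).\]
They are invariant under $N_{M'}$, and $y_i(t^{-1}\nu t,x\cdot t)=t_i^{-1}t_r\,y_i(\nu,x)$.

Let $\cQ\in\Xc$. Then $y^a=\prod y_i^{a_i}$ belongs to $L_k\otimes\C[X]$. Indeed, in each block $L_k$ is spanned by the products that contain, for each $i$, exactly $k_{i+1}-k_i$ minors formed from the rows of the block up to row $i$. On $N_M$, the constant $1$ and the entries in row $i$ are such minors. So the claim follows from $0\le a_i\le k_{i+1}-k_i$. No bound on $a_n$ is needed, since $y_n$ does not involve $\nu$.

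Let $\phi_i$ be the character $\epsilon_i'\epsilon_i^{-1}$ of $\Z_p^\times$, extended by zero to $\Q_p$. Put
\[\phi_\cQ=1_{Y(\Z_p)}\prod_{i\ne r}\phi_i(y_i),\qquad\varphi_\cQ=\vartheta_Q(\phi_\cQ\,y^a)\in\pi.\]
The functions $\phi_\cQ y^a$ are the specializations of one continuous function $\boldsymbol\Phi:Y(\Z_p)\to\R$. It is supported where all $y_i$ are units. Its value there is the ratio of the images of $(y_i)\in T'(\Z_p)$ in $\I'$ and in $\I$.

The form $\varphi_\cQ$ is nearly holomorphic and fixed by $N'(\Z_p)$. At infinity it is a highest weight vector of weight $-k'$ for $M'$, and its weight in the $r$th coordinate is $\sum a_i-k_r=m$. The same is true of its tame translates. For any such translate $\varphi$, comparison of $\varpi$ with $\varpi'$ gives
\begin{equation}\label{eq:restrict}
\widehat\varphi(h)=\mho^m\,\widehat{\varphi|_H}(h)\qquad(h\in H(\A^{p\infty})).
\end{equation}

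\subsection{The ordinary projection}
Let $t_0=\diag(p1_{r-1},1_s)$, and let $t_1\in T'(\Q_p)$ be strictly dominant. The following lemma is the unitary analogue of an observation of Hida; compare \cite{ZL}.

\begin{lemma}\label{lem:ord}
Let $F$ be a nearly holomorphic form on $H$ which is fixed by $N'(\Z_p)$ and is a highest weight vector of weight $-k'$ for $M'$. Then the $p$-adic limit $eF=\lim_i\cU_{t_1}^{i!}\lim_j\cU_{t_0}^{j!}F$ exists and is an ordinary holomorphic cusp form.
\end{lemma}

\begin{proof}
Let $\mathcal N_d$ be the space of such forms, of a fixed level, that are killed by $\mathrm{Sym}^{d+1}\p_-'$. The maps $F\mapsto ZF$ with $Z\in\mathrm{Sym}^d\p_-'$ embed $\mathcal N_d/\mathcal N_{d-1}$ into a finite sum of spaces of holomorphic cusp forms. So $\mathcal N_d$ is finite-dimensional.

Since $t_0$ acts on $\p_-'$ by $p^{-1}$, we have $Z\cU_{t_0}F=p^d\,\cU_{t_0}ZF$. Hence the eigenvalues of $\cU_{t_0}$ on $\mathcal N_d/\mathcal N_{d-1}$ are divisible by $p^d$. The inner limit therefore exists and lies in $\mathcal N_0$, where the outer limit is Hida's projector.
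\end{proof}

\subsection{Construction of theta elements}\label{ss:theta}
Put $\mathscr P(\varphi,\varphi')=\int_{H(\Q)\backslash H(\A)}\varphi(h)\varphi'(h)\,dh$.

The representation $\sigma_p^\vee$ is a quotient of $\mathrm{Ind}_{B'}\chi'^{-1}$. The vector $W_p^\flat$ is the image of a section whose restriction to the opposite unipotent group $\bar N'$ has mass one and is concentrated near the identity. Pairing with a form $F$ on $H$ defines an element of $\mathrm{Ind}_{B'}\chi'$, and for $t$ sufficiently dominant $\mathscr P(F,\varphi^\flat)$ is its value at the identity. Call this value $\ell(F)$.

Then $\ell(bF)=(\chi'\delta_{B'}^{1/2})(b)\,\ell(F)$ for $b\in B'(\Q_p)$. On the forms of Lemma \ref{lem:ord} it follows that $\ell\circ\cU_t=\alpha'(t)\ell$, and so $\ell\circ e=\ell$. As $\ell$ is non-zero on $\sigma_p^{N'(\Z_p)}$ and the ordinary vectors form a line, $\Omega_{\g_{Q'}}=\ell(\g_{Q'})\ne0$. Tame Hecke operators act on $\ell$ by their eigenvalues on $\g_{Q'}$.

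\begin{proposition}\label{prop:theta}
For $\xi\in\cO[G(\A^{p\infty})]$ there is $\Theta_\xi\in\R'$ which is regular at every $\cQ\in\Xc$ and satisfies
\[\cQ(\Theta_\xi)=\mho^m\,\mathscr P(\xi\varphi_\cQ,\varphi^\flat)/\Omega_{\g_{Q'}}.\]
\end{proposition}

\begin{proof}
After averaging over $K'$ and clearing a fixed denominator, we may assume that $F_\cQ=\mho^m(\xi\varphi_\cQ)|_H$ is $K'$-invariant. By Proposition \ref{prop:measure} and (\ref{eq:restrict}), the element $\int\boldsymbol\Phi\,d\m_{h\xi}\in\R$ specializes to $\widehat{F_\cQ}(h)$ for $h\in H(\A^{p\infty})$.

On forms fixed by $N'(\Z_p)$, the operator $\cU_t$ of $H$ is a sum of terms $\nu\circ\mathrm{av}\circ t$ for the $*$-action. Here $\nu\in N_{M'}(\Z_p)$, and $\mathrm{av}$ is the average over $U'(\Z_p)$. In the action (\ref{eq:action}), $\mathrm{av}$ is multiplication by a characteristic function. So $\cU_t$ acts on compactly supported continuous $\R$-valued functions on $Y(\Q_p)$. Hence the avatars of $\cU_{t_1}^{i!}\cU_{t_0}^{j!}F_\cQ$ at $h$ are also interpolated by elements of $\R$.

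A sequence in $\R$ which converges at every point of $\Xc$ converges in $\R$. To see this, enumerate $\Xc$ and let $\mathfrak a_i$ be the ideal of its first $i$ points. The sequence converges in each $\R/\mathfrak a_i$. Since $\bigcap\mathfrak a_i=0$, Chevalley's lemma shows that $\mathfrak a_i\to0$. We conclude that there is $\mathbf J:H(\A^{p\infty})\to\R$ with $\cQ(\mathbf J(h))=\widehat{eF_\cQ}(h)$.

Fix $\cQ_0=(Q_0,Q_0')\in\Xc$. The fibre of $\mathbf S'$ at $Q_0'$ is a space of classical cusp forms, hence a semisimple module for the tame Hecke algebra. The eigencharacter of $\g_{Q_0'}$ occurs in it once, by multiplicity one and uniqueness of the ordinary line. Choose a tame Hecke operator $T_1$, with integer coefficients, whose eigenvalue on $\g_{Q_0'}$ is a simple eigenvalue on this fibre. Write its characteristic polynomial on $\mathbf S'$ as $(x-\beta)P_1(x)$, where $T_1\g=\beta\g$. Put $T_2=P_1(T_1)$ and $\eta=P_1(\beta)$. Then $Q_0'(\eta)\ne0$.

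Choose $h$ such that the value $\g(x_h)\in\I'$ does not vanish at $Q_0'$, and set
\[\Theta_\xi=\frac{(T_2\mathbf J)(h)}{\eta\,\g(x_h)}.\]
Let $\cQ\in\Xc$ be any point at which the denominator is non-zero. By Lemma \ref{lem:ord} and the control theorem, $eF_\cQ$ lies in the fibre of $\mathbf S'$ at $Q'$. On this fibre $\eta^{-1}T_2$ is a projector onto $\C\g_{Q'}$. Hence $\eta^{-1}T_2\,eF_\cQ=\cQ(\Theta_\xi)\,\g_{Q'}$, and applying $\ell$ gives the stated formula at $\cQ$. These points are Zariski dense, so $\Theta_\xi$ does not depend on $\cQ_0$ or on the other choices.
\end{proof}

\part{Analytic Theory}

\section{The central value formulas}

\subsection{The Ichino--Ikeda formula}
Let $\Delta=\prod_v\Delta_v=\prod_{i=1}^nL(i,\epsilon_{E/\Q}^i)$. Factor the Tamagawa measure of $H$ as $\prod dh_v$, giving volume $1$ to a maximal compact subgroup at each finite place. For $W\in\pi_v$ and $W'\in\sigma_v^\vee$ put
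\begin{equation}\label{eq:local}
\cI_v(W,W')=\frac{L(1,\pi_v,\Ad)L(1,\sigma_v,\Ad)}{\Delta_v\,L(\half,\pi_v\times\sigma_v^\vee)}\int_{H(\Q_v)}\langle hW,W^\natural\rangle_v\langle W'^\natural,hW'\rangle_v\,dh.
\end{equation}
This equals $1$ for unramified data \cite{NH}. We have $\mathscr P(\varphi^\natural,\varphi'^\natural)=\mathscr P(\varphi,\varphi')$. So the Ichino--Ikeda formula for tempered cuspidal representations \cite{Zh,BLZZ,BCZ} reads
\begin{equation}\label{eq:II}
\mathscr P(\varphi,\varphi')^2=\Delta\,\frac{L(\half,\pi\times\sigma^\vee)}{\Xi_{\f_Q}\Xi_{\g_{Q'}}}\prod_v\cI_v(\varphi_v,\varphi_v')
\end{equation}
for $\varphi=\otimes\varphi_v\in\pi$ and $\varphi'=\otimes\varphi_v'\in\sigma^\vee$.

\subsection{An application of the splitting lemma}
Let $l$ be a split prime, possibly $p$. Let $\varsigma$ be the permutation matrix with $\varsigma h\varsigma^{-1}=\diag(h,1)$ for $h\in H(\Q_l)$. Put
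\[Z(\tau,W,W')=\int_{N'\backslash H(\Q_l)}W(\varsigma h)W'(h)|\det h|^{\tau-1/2}\,dh.\]
We omit $\tau$ when $\tau=\half$. Let $\gamma_l$ and $\varepsilon_l$ be the values at $\half$ of the gamma and epsilon factors of $\pi_l\times\sigma_l^\vee$, viewed on $\GL_n\times\GL_{n-1}$. Let $L_l^+$ and $L_l^-$ be the values at $\half$ of the $L$-factors of this pair and of its dual. Thus $L(\half,\pi_l\times\sigma_l^\vee)=L_l^+L_l^-$.

The splitting lemma \cite[Proposition 4.10]{Zh} states that
\[\cI_l(W,W')=Z(W,W')Z(W^\natural,W'^\natural)/(L_l^+L_l^-).\]
Since $D\in H(\Q_l)$, the functional equation of \cite{JPSS} gives
\begin{equation}\label{eq:FE}
Z(W^\natural,W'^\natural)=Z(\widetilde W,\widetilde{W'})=\omega_{\sigma_l}(-1)^{n-1}\gamma_l\,Z(W,W'),
\end{equation}
where $\omega_{\sigma_l}$ is the central character. Therefore
\begin{equation}\label{eq:split}
\omega_{\sigma_l}(-1)^{n-1}\cI_l(W,W')=\frac{\gamma_l\,Z(W,W')^2}{L_l^+L_l^-}=\varepsilon_l\left(\frac{Z(W,W')}{L_l^+}\right)^2.
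\end{equation}

\subsection{The local integrals at ramified split primes}

\begin{lemma}\label{lem:rigid}
Let $\mathfrak l\nmid p$ be a prime of $E$. After enlarging $\I$, there are square-integrable parameters $\rho_j$ over $\overline\Q$ and units $\beta_j\in\I^\times$ with the following property. For every $Q\in\X_\f$, the base change of $\pi$ has parameter $\bigoplus_j\rho_j\otimes\mathrm{unr}(Q(\beta_j))$ at $\mathfrak l$.
\end{lemma}

\begin{proof}
This is the rigidity of automorphic types; cf.\ \cite{Saha}. By \cite{Car}, the parameter is, up to a fixed twist, the Weil--Deligne representation of the Galois representation of $\pi$. The traces of these Galois representations interpolate to a pseudocharacter over $\I$. Its generic Weil--Deligne representation is a sum of the stated shape.

Specialize this sum at $Q$. The result has the same Weil group representation as the parameter of $\pi$, and its monodromy is at least as large \cite[\S7.8]{BC}. A tempered parameter has the largest monodromy compatible with its Weil group representation. So the two agree.
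\end{proof}

We apply the lemma to $\g$ as well, obtaining units $\beta_j'\in\I'^\times$, and we adjoin square roots of all these units. Let $S$ be the set of split primes $l\ne p$ at which $K_l$ or $K_l'$ is not maximal, and let $l\in S$. Then $\omega_{\sigma_l}(-1)$ is constant. The epsilon factors of $\pi_l$, $\sigma_l$ and $\pi_l\times\sigma_l^\vee$ are interpolated by squares of units of $\R[1/p]$.

Moreover $1/L_l^\pm=\cQ(P_l^\pm)$ with $P_l^\pm\in\R[1/p]$. Each $P_l^\pm$ is a product of factors $1-w$, where $w$ is a constant multiple of some $(\beta_i/\beta_j')^{\pm1}$. By temperedness, the complex absolute value of $\cQ(w)$ is at most $l^{-1/2}$ for $\cQ\in\Xc$.

\begin{proposition}\label{prop:tame}
Let $l\in S$.
\begin{enumerate}
\item There are $\xi_l^\pm\in\cO[G(\Q_l)]$ and $u_l^\pm\in\R[1/p]^\times$ such that $\cI_l(\xi_l^\pm W_l,W_l^\flat)=\cQ(u_l^\pm P_l^\pm)^2$ for all $\cQ\in\Xc$.
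\item No height one prime of $\R'$ contains both $P_l^+$ and $P_l^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $W$ and $W'$ be Whittaker functions fixed by the principal congruence subgroups of level $l^{c_0}$. A suitable Fourier sum over the unipotent matrices supported in column $j+1$ multiplies the restriction of $W$ to $\GL_j$ by the characteristic function of the set
\[\{h\mid\text{the last row of }h\text{ is}\equiv(0,\dots,0,1)\bmod l^{c_j}\}.\]
Apply these operators for $j=1,\dots,n-1$ in turn. At each step take $c_j\ge c_0$ so large that the vector already obtained has level $l^{c_j}$.

A matrix in the displayed set is a product $u\,\diag(h',1)\,\bar b$, with $u$ upper unipotent, $h'\in\GL_{j-1}$, and $\bar b\equiv1\bmod l^{c_j}$ lower triangular. By induction, the final vector restricted to $\GL_{n-1}$ is supported on $N_{n-1}J$ and equals $W(1)$ on $J$. Here $J$ is an open compact set of lower triangular matrices congruent to $1$ modulo $l^{c_0}$. We thus get an element $\xi$, depending only on $c_0$, with
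\[Z(\xi W,W')=v\,W(1)W'(1),\qquad v\in\Q^\times.\]
By (\ref{eq:split}) we may take $\xi_l^+=\xi$.

For $\xi_l^-$ we use \cite[Proposition 6.2]{HY}. It states that a diagonal translate of $\widetilde W_l$, depending only on the conductor, is $\varepsilon(\half,\pi_l,\psi_l)^{n-1}$ times the normalized essential vector of $\pi_l^\vee$. The same applies to $W_l^\flat$. Apply the construction above to these two translates, and use the $H(\Q_l)$-invariance of $Z$. We get $\xi_l^-$ such that $Z(\widetilde{\xi_l^-W_l},\widetilde{W_l^\flat})$ is interpolated by a unit. The assertion follows from (\ref{eq:FE}) and (\ref{eq:split}).

(2) Let $\Gamma\simeq\Z_p$ be the anticyclotomic quotient of $\U(1)(\Q)\backslash\U(1)(\A)$. The continuous characters of $\Gamma$ act on ordinary $p$-adic forms on $H$ by twisting through the determinant. They form a connected group, which therefore preserves the component of $\g$ in the spectrum of the Hecke algebra. A character $\varrho$ multiplies all Frobenius eigenvalues at $\mathfrak l\mid l$ by $\varrho(\mathfrak l)$.

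Differentiating this action gives a derivation $\partial$ of $\Frac\I'$ with $\partial\beta_j'=\kappa\beta_j'$ for all $j$. The constant $\kappa$ is non-zero, because the split prime $\mathfrak l$ has infinite order in $\Gamma$. Extend $\partial$ to $\R'$ by $\I$-linearity.

Suppose that a height one prime $\mathfrak D$ contains factors $1-w^+$ of $P_l^+$ and $1-w^-$ of $P_l^-$. Then it contains $1-w^+w^-$. This element is non-zero by the bound above, and it is killed by $\partial$. Writing it as a unit times a power of a uniformizer of $\R'_{\mathfrak D}$, we see that $\partial$ preserves the maximal ideal. But $\partial(1-w^+)=\kappa w^+$ is a unit, a contradiction.
\end{proof}

\subsection{The local integrals at non-split primes}
For related results on local periods in families, see Cai and Fan \cite{CF}.

\begin{proposition}\label{prop:nonsplit}
Let $q\in\Sigma$. There is an element of $\Frac\R$ which is regular at every $\cQ\in\Xc$, with value $\cI_q(\xi_qW_q,W_q^\flat)$.
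\end{proposition}

\begin{proof}
By Lemma \ref{lem:rigid} and temperedness, the $L$-factors in (\ref{eq:local}) are interpolated by elements which are regular and non-zero on $\Xc$. The coefficient $\langle gW_q,W_q^\natural\rangle_q$ is a normalized Hecke eigenvalue, and likewise for $\sigma_q$. So the integrand is the specialization of a function $H(\Q_q)\to\R[1/p]$, bi-invariant under a fixed open subgroup.

Let $b_1,\dots,b_d$ be free generators of the monoid of dominant elements in the Cartan decomposition of $H(\Q_q)$ with respect to a special maximal compact subgroup. They are also dominant in $G(\Q_q)$. The modulus characters of the minimal parabolic subgroups satisfy $\delta_G(b_i)<\delta_H(b_i)$. Let $J$ be a small open subgroup of $(G\times H)(\Q_q)$ with an Iwahori factorization, and put $T_i=\delta_H(b_i)^{-1}e_Jb_ie_J$.

By the Cartan decomposition, the integral is a fixed finite linear combination of series
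\[\sum_{(n_i)}\Bigl\langle\prod_iT_i^{n_i}\,v,v^\vee\Bigr\rangle,\]
in which each $n_i$ is either $0$ or runs over the positive integers. Every term is interpolated in $\R[1/p]$.

Let $R_i(x)=\det(1-xT_i)$, computed on the $J$-invariants of the direct sum of the $L$-packet of $\pi_q\otimes\sigma_q^\vee$. In Lemma \ref{lem:rigid} the summands with non-constant $\beta_j$ occur in conjugate-dual pairs, since the sum is conjugate self-dual. So this direct sum is parabolically induced from unramified twists of a fixed representation. Hence $R_i$ has coefficients in $\R[1/p]$.

By temperedness, the eigenvalues of $T_i$ at $\cQ$ have absolute value at most $(\delta_G/\delta_H)(b_i)^{1/2}<1$. By the Cayley--Hamilton theorem each series is therefore the specialization of an element of $\prod_iR_i(1)^{-1}\R[1/p]$, and no $R_i(1)$ vanishes at $\cQ$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}
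By Proposition \ref{prop:arch} below, $\cI_\infty(y^a,W_\infty^\flat)$ is a non-zero constant $C_\infty$. Put $C=\Delta C_\infty$. By Theorem \ref{thm:p} below, (\ref{eq:split}), and the multiplicativity of gamma factors,
\[\cI_p(W_{f_{\phi_\cQ}},W_p^\flat)=C_p^2\,\omega_{\sigma_p}(-1)^{n-1}\cE_p(\cQ).\]
Here $\omega_{\sigma_p}(-1)=(-1)^{|k'|}Q'(-1)$, and the sign $Q'(-1)$ is independent of $Q'$.

Choose a sign $e_l$ for each $l\in S$, and put $\xi=\prod_{q\in\Sigma}\xi_q\prod_{l\in S}\xi_l^{e_l}$. Propositions \ref{prop:theta} and \ref{prop:tame}(1), together with (\ref{eq:II}), give a unit $u\in\R[1/p]^\times$ such that
\[\cQ(\Theta_\xi)^2=\cQ\Bigl(u\prod_{l\in S}P_l^{e_l}\Bigr)^2\,L^{\rm alg}(\cQ)\prod_{q\in\Sigma}\cI_q(\xi_qW_q,W_q^\flat).\]
So $\mathscr L=\Theta_\xi/(u\prod P_l^{e_l})$ is regular on $\Xc$ and has the required values. By density it is unique up to sign, and in particular independent of $(e_l)$ up to sign. At a given height one prime of $\R'$, Proposition \ref{prop:tame}(2) lets us choose $(e_l)$ so that every $P_l^{e_l}$ is a unit. Since $\R'$ is normal, $\mathscr L\in\R'$. This proves (1).

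Let $\cQ$ be as in (2), and let $\ell_q$ be a non-zero invariant form on $\pi_q\otimes\sigma_q^\vee$. It is unique up to a scalar \cite{AGRS}, and the local integral does not vanish identically \cite{BP}. Hence $\cI_q(W,W')$ is a non-zero multiple of $\ell_q(W\otimes W')^2$. By irreducibility there is $\xi_q\in G(\Q_q)$ with $\ell_q(\xi_qW_q\otimes W_q^\flat)\ne0$. Let $\mathbf L$ be $\mathscr L^2$ divided by the elements of Proposition \ref{prop:nonsplit}. It is regular with value $L^{\rm alg}$ at $\cQ$, and on a Zariski dense subset of $\Xc$ on which any two choices can be compared. So it does not depend on $(\xi_q)$, and (2) follows. \qed

\section{The non-archimedean computation}

\begin{theorem}\label{thm:p}
There is $C_p\in\Q^\times$, depending only on $p$, $r$ and $s$, such that for $\cQ\in\Xc$
\[Z(\tau,W_{f_{\phi_\cQ}},W_p^\flat)=\pm C_p\prod_{i\le j,\ j\ne r}\gamma(\tau,\chi_i\chi_j'^{-1},\psi_p)^{-1}.\]
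\end{theorem}

In the proof, $\doteq$ denotes equality up to a sign and such a constant. Put $f=f_{\phi_\cQ}$.

\subsection{Integration over the open orbit}
We use \cite[Lemma 1.1 and Theorem 1.6]{LLSS}. There are explicit matrices $\mathsf z_j\in\GL_j(\Z)$ such that, over every local field, $(\mathsf z_n,\mathsf z_{n-1})$ represents the unique open $\GL_{n-1}$-orbit on the product of the two flag varieties. For $f_1\in I(\nu)$ and $f_2\in I(\nu')$ one has
\begin{multline}\label{eq:LLSS}
\int_{\GL_{n-1}}f_1(\mathsf z_n\diag(h,1))\,f_2(\mathsf z_{n-1}h)\,|\det h|^{\tau-1/2}dh\\
=\pm\prod_{i+j\le n}\gamma(\tau,\nu_i\nu_j',\psi_p)\int_{N_{n-1}\backslash\GL_{n-1}}W_{f_1}(\diag(h,1))\,W_{f_2}(h)\,|\det h|^{\tau-1/2}dh.
\end{multline}
Here $W_{f_2}$ is formed with $\psi_p^{-1}$. The identity holds when the real exponent of $\nu_i\nu_j'|\cdot|^\tau$ is less than $1$ for $i+j\le n$ and positive for $i+j>n$.

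Both sides of Theorem \ref{thm:p} are Laurent series in $p^{-\tau}$ whose coefficients depend polynomially on unramified twists of $\chi$ and $\chi'$. So we may assume these inequalities.

Take $f_1=\varsigma f$. We have $W_p^\flat=W_{f_2}$, where $\nu'$ is $\chi'^{-1}$ in reverse order and $f_2(w_{n-1}\,\cdot)$ is the section of $\mathrm{Ind}_{B'}\chi'^{-1}$ described in \S\ref{ss:theta}. The gamma factors in (\ref{eq:LLSS}) are then those of Theorem \ref{thm:p}, except for the $s$ factors with $i=j>r$.

Substitute $h=\mathsf z_{n-1}^{-1}w_{n-1}b\bar n$ with $b\in B'$ and $\bar n\in\bar N'$. When the element $t$ defining $W_p^\flat$ is sufficiently dominant, the left side of (\ref{eq:LLSS}) becomes
\[\Lambda\doteq\int_{B'}f(\gamma_0b)\,(\chi'^{-1}\delta_{B'}^{1/2})(b)\,|\det b|^{\tau-1/2}\,d_lb.\]
Here $d_lb$ is a left Haar measure, $\gamma_0\in\GL_n(\Z)$, and $\bar B\gamma_0B'$ is open over every local field. It remains to show that
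\begin{equation}\label{eq:Lambda}
\Lambda\doteq\prod_{j>r}\gamma(\tau,\chi_j\chi_j'^{-1},\psi_p)^{-1}.
\end{equation}

\subsection{Reduction to Tate integrals}
For $g\in N$ put $y_i=g_{ir}$ for $i<r$, and $z_j=-(g^{-1})_{rj}$ for $j>r$. These are coordinates on $N/N'$. For $t\in T'$, the map $g\mapsto t^{-1}gt$ multiplies them by $t_i^{-1}$ and $t_j$ respectively. So the open double coset is the part of $\bar BN$ where all the coordinates are non-zero.

The leading principal minors of $\gamma_0$ are integers which are non-zero modulo every prime, and then so are its coordinates. Hence $\gamma_0\in\bar B(\Z)g_0$, where $g_0\in N(\Z)$ has all coordinates $\pm1$.

If $g=\nu u$, then $(z_j)=u_{(r)}\nu_2^{-1}$, where $u_{(r)}$ is the last row of $u$. So the contribution of $x^{(r)}$ to $\tr xu$ is $\sum_{j>r}z_jy_j$, in the notation of \S\ref{ss:monomial}. Integration over the other columns of $x$ forces the other rows of $u$ to be integral. It follows that
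\[\int_{N'}f(gn')\,dn'=\prod_{i<r}\phi_i(y_i)\prod_{j>r}\widehat\phi_j(z_j),\]
where $\widehat\phi_j$ now denotes the Fourier transform with respect to $\psi_p$.

Write $b=tn'$. Then $f(g_0b)=(\chi\delta_B^{-1/2})(t)\,f(t^{-1}g_0t\,n')$. Since $(\delta_B/\delta_{B'})(t)=\prod_{i<r}|t_i|\prod_{j>r}|t_j|^{-1}$, we obtain
\[\Lambda\doteq\prod_{i<r}\int\phi_i(t^{-1})\,\chi_i\chi_i'^{-1}(t)\,|t|^{\tau-1}d^\times t\ \prod_{j>r}\int\widehat\phi_j(t)\,\chi_j\chi_j'^{-1}(t)\,|t|^\tau d^\times t.\]
On $\Z_p^\times$ we have $\phi_i=\chi_i\chi_i'^{-1}$. So each integral with $i<r$ is the volume of $\Z_p^\times$. By Tate's functional equation, each integral with $j>r$ is $\pm\gamma(\tau,\chi_j\chi_j'^{-1},\psi_p)^{-1}$ times this volume. This proves (\ref{eq:Lambda}) and Theorem \ref{thm:p}. \qed

\part{Appendices}
\appendix

\section{Archimedean computations}

\begin{proposition}\label{prop:arch}
For $\cQ\in\Xc$, the number $\cI_\infty(y^a,W_\infty^\flat)$ is a non-zero constant depending only on $r$, $s$ and the Haar measure.
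\end{proposition}

For $(r,s)=(2,1)$ this is \cite[Proposition B.3]{HHY}, proved there by theta correspondence. Januszewski \cite{Jan} has computed related integrals for $s=1$.

\subsection{Gelfand--Tsetlin vectors}
Put $v_0=W_\infty$. It is a highest weight vector for $\mathfrak{gl}_n$ with respect to the order $\prec$, in which $r$ is the last index. Let $(\ ,\ )$ be the symmetric bilinear form on $\pi_\infty$ with $(v_0,v_0)=1$ and $(E_{ij}v,w)=(v,E_{ji}w)$. Let $\bar{\mathfrak n}'$ be the span of the lowering operators of $\mathfrak{gl}_{n-1}$, and let $\mathsf p$ be the orthogonal projection with kernel $\bar{\mathfrak n}'\pi_\infty$.

Put $E^a=\prod_{i\ne r}E_{ri}^{a_i}$, $a!=\prod a_i!$ and $[x]_d=x(x-1)\cdots(x-d+1)$. For $i\prec j$ set
\[R_{ij}=\frac{[\lambda_i-\lambda_j-1]_{a_i}}{[\lambda_i-\mu_j-\half]_{a_i}},\]
where the denominator is omitted if $j=r$.

\begin{lemma}\label{lem:GT}
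$(\mathsf pE^av_0,E^av_0)=a!\prod_{i\prec j}R_{ij}$.
\end{lemma}

\begin{proof}
First consider a finite-dimensional representation in place of $\pi_\infty$. Put $A=\prod_{i\prec j\ne r}[\lambda_i-\mu_j-\half]_{a_i}$. Let $w=\prod z_{ri}^{a_i}v_0$, where the $z_{ri}$ are the lowering operators of \cite[\S2.1]{Mol}, written in increasing order. This is a highest weight vector for $\mathfrak{gl}_{n-1}$, and by \cite[Proposition 2.4]{Mol}
\[(w,w)=a!\,A\prod_{i\prec j}[\lambda_i-\lambda_j-1]_{a_i}.\]
Put $h_i=E_{ii}-\mathrm{pos}(i)$. The operator $z_{ri}$ is $E_{ri}\prod_{i\prec j\ne r}(h_i-h_j)$ plus terms that begin with some $E_{ji}$, where $i\prec j\ne r$. Such an $E_{ji}$ commutes with $E_{ri'}$ for all $i'\preceq i$. Expanding from the left, we get $w\equiv A\,E^av_0$ modulo the image of $\bar{\mathfrak n}'$. Hence $w=A\,\mathsf pE^av_0$, and the formula follows in this case.

In general, replace $k_j$ by $k_j-x$ for all $j>r$, keeping $a$ fixed. The space $\mathrm{Sym}(\p_+)\otimes L_k$ and the action of $\bar{\mathfrak n}'$ on it do not change, and the form is polynomial in $x$. So the left side is a ratio of Gram determinants, and is rational in $x$. It is regular at $x=0$, where the form is definite on each weight space by unitarity. For large integers $x$, the module agrees in the relevant degree with its finite-dimensional quotient. So the identity holds for infinitely many $x$, and hence at $x=0$.
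\end{proof}

\subsection{The norm of the branching monomial}
Put $a^*=\sum_{j>r}a_j$. Write $i\sim j$ if $i$ and $j$ lie in the same block of $M$.

\begin{lemma}\label{lem:norm}
$(\mathsf py^a,y^a)=c^{2a^*}a!\prod_{j\le r<i}R_{ij}\prod_{i<j,\ i\sim j}R_{ij}^{-1}$.
\end{lemma}

\begin{proof}
Consider the $M'$-module $V=\C[E_{r,r+1},\dots,E_{rn}]\otimes L_k$. Let $(\ ,\ )_0$ be the product of the form on $L_k$ with the form on polynomials for which monomials are orthogonal and $\prod E_{rj}^{b_j}$ has norm $\prod b_j!$. Let $\mathsf p_0$ be the corresponding projection onto the $M'$-highest weight vectors.

By the branching rule and Pieri's rule, the highest weight vectors of weight $-k'$ in $V$ form a line. It is spanned by $v=c^{-a^*}y^a$. Pairing with $v_0\in L_k$ is evaluation at $\nu=1$. For $i<r$, the operator $E_{ir}$ acts on polynomials in $y_1,\dots,y_{r-1}$ as $\partial/\partial y_i$ along the last column of $\nu_1$. Hence $(v,E^av_0)_0=a!$.

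Put $N_0=(\mathsf p_0E^av_0,E^av_0)_0$. This is a product of two factors. The first is given by the finite-dimensional case of Lemma \ref{lem:GT} for $\mathfrak{gl}_r$. The second is the leading coefficient in $x$ of the same formula for $\mathfrak{gl}_{s+1}$, on the indices $r+1,\dots,n,r$. Indeed, in degree $d$ the form $(\ ,\ )$ on that module is $x^d(\ ,\ )_0+O(x^{d-1})$. Therefore
\[N_0=a!\prod_{i<j,\ i\sim j}R_{ij}.\]
Now $v=(a!/N_0)\,\mathsf p_0E^av_0$, and so $\mathsf pv=(a!/N_0)\,\mathsf pE^av_0$. Apply Lemma \ref{lem:GT}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:arch}}
The restriction of $\pi_\infty$ to $H(\mathbb R)$ is an orthogonal sum of highest weight modules. Their highest weights are those of $V\simeq\pi_\infty/\p_+'\pi_\infty$. So they are pairwise distinct holomorphic discrete series, and $\mathsf py^a$ is the component of $y^a$ in $\sigma_\infty$.

Conjugation acts on $\mathfrak{gl}_n$ by $Z\mapsto-D^{-1}\,{}^tZD$. With the normalization of \S\ref{ss:periods} this gives $\langle v,w^\natural\rangle_\infty=(v,Dw)/\dim L_k$. We also have
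\[Dy^a=k'(D')^{-1}y^a,\qquad\langle W_\infty^{\flat\natural},W_\infty^\flat\rangle_\infty=k'(D')\dim L_{k'}.\]
By Schur orthogonality the integral in (\ref{eq:local}) equals
\begin{equation}\label{eq:Schur}
\frac{\dim L_{k'}}{d(\sigma_\infty)\dim L_k}\,(\mathsf py^a,y^a).
\end{equation}
The formal degree $d(\sigma_\infty)$ is a constant times $\prod_{i<j}(\mu_i-\mu_j)$.

Put $G_{ij}=\Gamma(|\lambda_i-\mu_j|+\half)$, so that $G_{ii}=a_i!$. For $j\ne r$ we find
\begin{align*}
R_{ij}^{-1}&=\frac{G_{ij}G_{ji}}{\Gamma(\lambda_i-\lambda_j)\,\Gamma(\mu_i-\mu_j+1)}&&(i<j,\ i\sim j),\\
R_{ij}&=\frac{G_{ij}G_{ji}}{\Gamma(\lambda_j-\lambda_i+1)\,\Gamma(\mu_j-\mu_i)}&&(j<r<i).
\end{align*}
For $j=r$ the factors involving $\mu_j$ are omitted, and the second formula acquires the sign $(-1)^{a_i}$. Note that $-c^2=(2\pi)^{-2}$. By Lemma \ref{lem:norm} and Weyl's dimension formula, (\ref{eq:Schur}) is therefore a constant times
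\begin{equation}\label{eq:gamma}
(2\pi)^{-2a^*}\frac{\prod_{i,j}G_{ij}}{\prod_{i<j}\Gamma(\lambda_i-\lambda_j+1)\prod_{i<j}\Gamma(\mu_i-\mu_j+1)}.
\end{equation}

Up to a constant, $L(\half,\pi_\infty\times\sigma_\infty^\vee)/(L(1,\pi_\infty,\Ad)L(1,\sigma_\infty,\Ad))$ is the quotient in (\ref{eq:gamma}) with each $\Gamma(x)$ replaced by $(2\pi)^{-x}\Gamma(x)$. Since $\lambda_i>\mu_j$ exactly for $i\le j$, counting coefficients gives
\[\sum_{i,j}|\lambda_i-\mu_j|-\sum_{i<j}(\lambda_i-\lambda_j)-\sum_{i<j}(\mu_i-\mu_j)=2\sum_{j>r}(\lambda_j-\mu_j)=2a^*+s.\]
So this ratio of $L$-factors is also a constant times (\ref{eq:gamma}). \qed

\section{Comparison of periods}

We deduce Theorem \ref{thm:21}. The groups in \cite{HHY} are written in a hyperbolic basis. In their hyperbolic plane we take for $e_1,e_3$ the columns of
\[A=\begin{pmatrix}-\delta/2&\delta/2\\1&1\end{pmatrix}.\]
Then $D=\diag(D_E,1,-D_E)$, and our involution of $H$ is theirs. Take $\xi_q=1$. By \cite[(7.8)]{HHY}, which rests on \cite{NH} and \cite[Proposition C.1]{HY}, we have $\cI_q=1$ at every non-split prime. With the measures of \cite[\S7.3]{HHY} the constant $C$ becomes algebraic, by \cite[(7.5) and Proposition B.3]{HHY}, so it can be absorbed into $\mathscr L$. It remains to compare $\Xi_{\g_{Q'}}\Omega_{\g_{Q'}}^2$ with $\Omega(\sigma)^2$. We write $\approx$ for equality up to the specialization of a fixed unit of $\I'[1/p]$.

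Let $g$ be the $p$-stabilized newform of $\sigma$ with first Fourier coefficient $1$. Put $\kappa=k_3'-k_1'$ and $y_0=\sqrt{D_E}/2$. Translate the adelic lift of $g$ used in \cite{HHY} by $\diag(y_0^{1/2},y_0^{-1/2})$ at infinity and by $A$ at the split primes. Multiply the result by $(-\delta)^{-k_1'}y_0^{-\kappa/2}$, and call it $\varphi_1$.

Write $A=A_1\diag(-\delta,1)$ with $A_1\in\mathrm{SL}_2(\Z_p)$. For $h\in H(\A^{p\infty})$ we have
\[\widehat{\varphi_1}(h)=Q'(\diag(-\delta,1))^{-1}\,\mho^\kappa\,g_h(\delta/2,A_1),\]
where $g_h$ is a tame translate of $g$. The bottom row $(\delta^{-1},\half)$ of $A_1^{-1}$, applied to the basis $(\delta/2,1)$, gives the vector $(1,0)\in E_\p\times E_{\bar\p}$. Hence $\mho^\kappa g_h(\delta/2,A_1)$ is the value of the $p$-adic elliptic modular form $g_h$ at the CM point with the Igusa structure of \S\ref{ss:periods}.

It follows that $\g_{Q'}\approx Q'(\mathbf a)\varphi_1$, where $\mathbf a$ is the first Fourier coefficient of $\g$. The product $\mathbf a\mathscr L$ does not change when $\g$ is rescaled. By the control theorem, $\g$ can be rescaled to be non-zero at any given point of discrete weight. So we may replace $\mathscr L$ by $\mathbf a\mathscr L$ and compute the periods for $\varphi_1$.

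Since ${}^tAw_2A=\delta^{-1}D'$, the local form $\langle W,W^\natural\rangle_l$ of \cite{HHY} is $\omega_{\sigma_l}(\delta)^{-1}$ times ours at each split prime. On the component of $\varphi_1$ at infinity their form takes the value $\delta^{-2k_1'}y_0^{-\kappa}$, and ours takes the value $(-1)^{k_3'}D_E^{-|k'|}$. The ratio of these is $2^\kappa(\iu\,\delta)^{|k'|}$.

By \cite[Corollary C.2]{HHY}, the Petersson pairing is a constant times $2^{\varkappa_\sigma-\kappa}L(1,\sigma,\Ad)$ times the product of their local pairings. Since $\delta^{|k'|}\omega_{\sigma_p}(\delta)^{-1}=Q'(\delta1_2)$, we get
\[\Xi_{\g_{Q'}}^{-1}\approx\iu^{\,|k'|}.\]
By \cite[Definition 7.12 and Lemma 8.8]{HHY},
\[\Omega(\sigma)^2\approx(-1)^{\kappa}\Bigl(2^{\varkappa_\sigma}L(1,\sigma,\Ad)\prod_l\langle W_l',W_l^\flat\rangle_l\Bigr)^2=(-1)^{|k'|}\bigl(\Xi_{\g_{Q'}}\Omega_{\g_{Q'}}\bigr)^2.\]
Therefore
\[\bigl(\Xi_{\g_{Q'}}\Omega_{\g_{Q'}}^2\bigr)^{-1}\approx\iu^{\,|k'|}\,\Omega(\sigma)^{-2}.\]
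For $n=3$ we have $\cE_\infty=1$. After adjoining a square root of the unit, Theorem \ref{thm:main}(1) gives the first assertion of Theorem \ref{thm:21}.

For the second assertion fix $Q$. The points $Q'$ with $k_1'=k_1$ and $k_3'\ge k_3$ are Zariski dense in $\mathrm{Spec}\,\I'$, because their finite parts are arbitrary. So the squares of the two elements, specialized at $Q$, are proportional as functions of $Q'$. The constant of proportionality is the ratio of the two periods at $Q$, and the assertion follows. \qed

\end{document}
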